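\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\bS}{\boldsymbol\Sigma}
\newcommand{\PP}{\mathbb P}
\newcommand{\UU}{\mathbb U}
\newcommand{\WW}{\mathbb W}
\newcommand{\bA}{\mathbb A}
\newcommand{\res}{\mathbin{\upharpoonright}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\cf}{\operatorname{cf}}
\newcommand{\Col}{\operatorname{Col}}
\newcommand{\HC}{\mathrm{HC}}
\newcommand{\ZFC}{\mathrm{ZFC}}
\newcommand{\lf}{\Vdash^{*}}
\newcommand{\fo}[1]{\mathrel{\mathsf{forc}_{#1}}}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}

\begin{document}

\title{Measurability up to a given level of the projective hierarchy
and a well-ordering on the next level}
\author{Claude}
\date{Autonomous unpublished manuscript}
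\maketitle

\begin{abstract}
Given $n\ge3$ and one inaccessible cardinal, we define a generic extension
of $L$ in which all $\bS^1_n$ sets of reals are Lebesgue measurable and
have the Baire and Ramsey properties, while the reals carry a good
lightface $\Delta^1_{n+1}$ well-ordering. In this model, non-measurable sets
first occur on the level $n+1$, and uniformization holds for all classes
$\Sigma^1_m$ with $m>n$. By a theorem of Shelah the hypothesis is optimal.
For general $n$, the best earlier construction used $n-2$ Woodin cardinals.
\end{abstract}

{\small\tableofcontents}

\section{Introduction}

Luzin's uniformization problem \cite{Lu} asks how far the axiom of choice
can be realized by explicit definitions. The same question applies to the
other classical products of this axiom: a well-ordering of the reals, a set
meeting every Vitali class exactly once, a non-measurable set.

Two extreme answers have long been known. In the constructible universe $L$
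the reals have a good $\Delta^1_2$ well-ordering. It yields
non-measurable $\Delta^1_2$ sets, and uniformization for all classes
$\Sigma^1_m$, $m\ge2$ (Addison \cite{Ad}). In Solovay's model \cite{So},
obtained from an inaccessible cardinal, all projective sets are measurable
and have the Baire property, and Levy's $\Pi^1_2$ set
\[
\Lambda=\{\langle x,x'\rangle\in\mathbb R^2: x'\notin L[x]\}
\]
(see \cite{Le}) has no projective uniformization. One wants to know whether
the border between these two kinds of behaviour can be put on a prescribed
level of the projective hierarchy, and at what cost in consistency strength.

Kanovei and Lyubetsky developed a forcing method for such questions. In
\cite{KL19} they made uniformization of sets with countable cross-sections
fail first on a given level. In \cite{KL24} they made a well-ordering of the
reals appear first on a given level. Their models satisfy
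$\omega_1=\omega_1^L$. Hence they contain non-measurable $\bS^1_3$
sets, whatever the given level is, since Shelah \cite{Sh} proved that
measurability of all $\bS^1_3$ sets makes $\omega_1$ inaccessible in $L$.

For measure and category, the sharpest possible border is the statement
\begin{enumerate}
\item[$(*)_n$] \emph{all $\bS^1_n$ sets are Lebesgue measurable and have the
Baire property, and there is a $\Delta^1_{n+1}$ well-ordering of the reals.}
\end{enumerate}
It holds in the canonical inner model with $n-1$ Woodin cardinals; see
\cite{St,HM}. The question whether it implies the determinacy true in that
model is known as the local form of the twelfth Delfino problem.
S.\,D.~Friedman treated the lowest cases by Jensen coding
\cite[Theorem 8.51]{Fr}, but his method does not go beyond the fourth level.
Friedman and Schindler \cite{FS} used $n-3$ strong cardinals to get regularity
of $\bS^1_n$ sets together with a $\Delta^1_{n+2}$ well-ordering, which is one
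level too high. Recently Hoffelner and M\"uller \cite{HM} forced $(*)_n$ over
the canonical model with $n-2$ Woodin cardinals, and asked whether their large
cardinal hypothesis can be weakened. In a related direction, Friedman and
Schrittesser \cite{FSc} combined Jensen coding with amalgamation to obtain,
from a Mahlo cardinal, a model where all projective sets are measurable but
some projective set lacks the Baire property.

\section{The main results}

We show that a single inaccessible cardinal suffices for every $n$.
A $\Delta^1_{n+1}$ well-ordering of the reals is \emph{good} if it has length
$\omega_1$ and the relation ``$u$ enumerates the predecessors of $x$'' is
$\Sigma^1_{n+1}$.

\begin{theorem}\label{main}
Let $n\ge3$, and suppose that $L$ has an inaccessible cardinal. Then $L$ has a
set-generic extension in which:
\begin{enumerate}
\item every $\bS^1_n$ set of reals is Lebesgue measurable and has the Baire
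and Ramsey properties;
\item the reals have a good $\Delta^1_{n+1}$ well-ordering, and hence
$\Sigma^1_m$-uniformization holds for all $m>n$;
\item the $\Pi^1_2$ set $\Lambda$ is not uniformizable by a $\bS^1_n$ set.
\end{enumerate}
\end{theorem}

For instance, this model has a Vitali set and a free ultrafilter on $\omega$
of class $\Delta^1_{n+1}$, but none of class $\bS^1_n$. Together with Shelah's
theorem, Theorem~\ref{main} gives the exact strength of $(*)_n$.

\begin{corollary}
For every $n\ge3$, the theory $\ZFC+(*)_n$ is equiconsistent with
$\ZFC+{}$``there is an inaccessible cardinal''.
\end{corollary}

In particular $(*)_n$ does not even imply $\Pi^1_1$-determinacy, as $0^\#$ does
not exist in a set-generic extension of $L$. The proof also has a limit case.

\begin{theorem}\label{limit}
If $L$ has an inaccessible cardinal, then it has a set-generic extension in
which all projective sets have the three properties in
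Theorem~\ref{main}\,\textup{(i)}, while $L(\mathbb R)$ satisfies the axiom of choice.
\end{theorem}

The model of \cite{HM} also satisfies Martin's axiom and
$\Sigma^1_n$-uniformization, while ours satisfies CH and (iii). We do not
determine the strength of $(*)_n$ with those additions, and we make no claim
about the perfect set property.

\section{Structure of the paper}

Let $\kappa$ be the least inaccessible cardinal of $L$. It will be $\omega_1$
of the model. A wide class of reals cannot help us: those which are generic
over $L$ for forcing of size less than $\kappa$ only lead back to Solovay's
model. So in Sections~\ref{lad}--\ref{key} we adjoin, along with collapsing
functions, sets $X_i\subseteq\kappa$ ($i<\kappa$), each of which can be decoded
from $X_i\cap\omega_1^L$. This is a version of Jensen coding \cite{BJW}. Almost
disjoint coding at successor cardinals \cite{JS}, coding along scales at singular
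cardinals, and the use of condensation to prove distributivity all come from
that theory; see also \cite{Fr}. Since we need not code a given class, a short
self-contained treatment is possible.

The sets $X_i$ are told apart by \emph{labels}, that is, by prescribed values
at a sparse set of cardinals (Section~\ref{lab}). The labels can be read by a
$\Pi^1_n$ formula, but are too sparse to affect simpler formulas. This device,
and the permutation-invariant auxiliary forcing relation of Section~\ref{aux},
adapt the method of \cite{KL19}.

The model $N=L[Y]$ is a submodel of the generic extension
(Section~\ref{mod}). The set $Y\subseteq\kappa$ is produced in $\kappa$ steps.
Each step applies a Boolean operation to the part of $Y$ already defined and to a
new block of generic objects. The result is kept, and the block is never used
again. Some operations keep one of two sets $X_i$ and discard the other,
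depending on a bit of $Y$. This makes $Y$ definable from the labels
(Section~\ref{wo}).

The main point is that \emph{every} operation is performed unboundedly often.
Then $\Sigma^1_n$ truth in $N$ does not depend on the order of the steps
(Section~\ref{tru}). Moreover, a Cohen or random real in $N$ can be viewed as
the result of one standard step, however it was actually produced
(Section~\ref{sma}). This replaces the amalgamation of forcing notions used in
\cite{Sh,FSc}. Claims (i) and (iii) of Theorem~\ref{main} follow in
Sections~\ref{reg} and~\ref{non}.

We fix $n$ with $3\le n\le\omega$. The case $n=\omega$ gives Theorem~\ref{limit}.

\section{Ladders}\label{lad}

\textbf{We argue in $L$ until generic objects are introduced.} Throughout the
paper, cardinals and cofinalities are those of $L$ unless another model is
named. The letters $\eta,\theta,\lambda,\mu,\rho$ denote infinite cardinals below
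$\kappa$. Limit cardinals are understood to be uncountable, so all limit
cardinals below $\kappa$ are singular.

Call a relation on $L_\kappa$ \emph{local} if a single formula defines it in all
$L_\eta$ with $\eta$ a limit cardinal. Being a cardinal is a $\Pi_1$ property,
so local relations are $\Delta_2$ over $L_\kappa$. All choices in this section are
the $<_L$-least ones, which makes the resulting objects local.

For each $\mu$, split the open interval $(\mu,\mu^+)$ into sets $J^\gamma_\mu$,
$\gamma<\mu$, of cardinality $\mu^+$. For each limit cardinal $\rho$, choose a
cofinal set $c_\rho\subseteq\rho$ of order type $\cf\rho$ which consists of
successor cardinals above $\cf\rho$.

\begin{definition}
For $\omega_1\le\xi<\kappa$ we define the \emph{ladder} $b_\xi$, an unbounded
subset of $|\xi|$.

(a) For the ordinals $\xi$ with $|\xi|=\mu^+$, choose sets $b_\xi\subseteq
J^0_\mu$ of cardinality $\mu^+$ whose pairwise intersections have cardinality
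at most $\mu$.

(b) Let $|\xi|=\rho$ be a limit cardinal. Let $\nu(\xi)<\rho^+$ be the least
$\nu$ such that $L_\nu$ is a model of $\mathrm{ZF}^-$ containing $c_\rho$ and a map
of $\rho$ onto $\xi$. By recursion on $\xi$, choose
$f_\xi\in\prod_{\mu\in c_\rho}J_\mu^{\cf\rho}$ which eventually strictly dominates
all $f_\zeta$ with $\rho\le\zeta<\xi$, and all functions in
$L_{\nu(\xi)}\cap\prod_{\mu\in c_\rho}\mu^+$. This is possible since only $\rho$
functions have to be dominated. Let $b_\xi$ be the range of $f_\xi$.
\end{definition}

Note that no cardinal belongs to a ladder.

\begin{lemma}\label{ad}
\begin{enumerate}
\item If $\xi\ne\zeta$ and $|\xi|,|\zeta|$ are limit cardinals, then
$b_\xi\cap b_\zeta$ is bounded in $|\xi|$.
\item Any $f\in\prod_{\mu\in c_\rho}\mu^+$ is eventually dominated by $f_\xi$ for
all sufficiently large $\xi<\rho^+$.
\end{enumerate}
\end{lemma}

\begin{proof}
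(i) This is clear if $|\zeta|\le|\xi|$. Let $|\zeta|>|\xi|$. If the two cardinals
have different cofinalities then the ladders are disjoint. Otherwise
$b_\zeta\cap|\xi|$ has fewer than $\cf|\xi|$ elements.
(ii) We have $f\in L_{\rho^+}$.
\end{proof}

In any outer model, a set $x\subseteq[\omega,\omega_1)$ has a unique
\emph{decoding} $x^*\subseteq[\omega,\kappa)$, defined by $x^*\cap\omega_1=x$ and
\[
\xi\in x^*\iff x^*\cap b_\xi\text{ is unbounded in }|\xi|
\qquad(\omega_1\le\xi<\kappa).
\]
We write $x^*(\xi)\in\{0,1\}$ for the truth value of $\xi\in x^*$, and similarly
for other sets of ordinals.

\section{Conditions}

A \emph{point} is a pair $w=\langle i,\xi\rangle$ with $i<\kappa$ and
$\omega\le\xi<\kappa$. Its \emph{index} is $i$, its \emph{level} is $|\xi|$, and
if $\xi\ge\omega_1$ then its \emph{ladder} is $b_w=\{i\}\times b_\xi$. A point is
\emph{singular} if its level is a limit cardinal. A \emph{slot} is a triple
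$\langle i,\theta,k\rangle$ with $i<\kappa$ and $k<\omega$. It has index $i$ and
level $\theta$. The possible \emph{values} of a point are $0$ and $1$, and those
of a slot of level $\theta$ are the ordinals below $\theta$.

\begin{definition}
A \emph{condition} is a function $p\in L$ which gives values to some points
and to finitely many slots, and satisfies the following for all $\mu$.
\begin{enumerate}
\item[(C1)] At most $\mu$ points of level $\mu$ have value $1$.
\item[(C2)] The points of level $\mu$ in $\dom p$ are covered by a set of
cardinality $\mu$ together with at most $\mu$ ladders $b_w$, where $w$ has level
$\mu^+$ and $p(w)=0$.
\item[(C3)] For every singular point $w$, whether or not it is in $\dom p$, we
have $p(w)=1$ if and only if $p$ takes the value $1$ unboundedly often on $b_w$.
\end{enumerate}
A condition is \emph{bounded} if it belongs to $L_\kappa$. Larger conditions are
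stronger.
\end{definition}

We speak of the \emph{ones} and \emph{zeros} of $p$ among the points. Two
functions \emph{agree} if their union is a function. The union of two conditions
which agree is a condition. For a set $a$ of indices, $p\res a$ is the
restriction of $p$ to the points and slots with indices in $a$. If $a\in L$, this
is again a condition. Constructible permutations of the indices act on conditions.

For a successor cardinal $\lambda$, let $\PP_\lambda$ be the set of conditions whose
points have levels $\le\lambda$ and whose slots have levels $<\lambda$. These
conditions have cardinality at most $\lambda$, by (C2). Every bounded condition
belongs to some $\PP_\lambda$. A zero can be added to a condition at any new
point, so a $\PP_\lambda$-generic filter gives values to all points and slots of
level $<\lambda$.

\section{Terms and local forcing}

An \emph{assignment} is a function $R$ giving values to all points and slots.
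An \emph{atom} is a formal statement that a certain point or slot has a certain
value. An \emph{event} is a Boolean combination of atoms. Here and below, Boolean
combinations are expressions in $L_\kappa$, built by negation and by disjunction
of sets of expressions. A \emph{term} is a family
$t=\langle B_e:e\in S\rangle\in L_\kappa$ of events, its \emph{entries}. It is a
\emph{real term} if $S=\omega$. For a term $t$ and a set $T$ of events put
\[
t[R]=\{e\in S:R\models B_e\},\qquad T[R]=\{B\in T:R\models B\}.
\]
An event or a term is \emph{below} $\lambda$ if it has fewer than $\lambda$
subexpressions and all its atoms have levels $<\lambda$.

We use two standard facts on relative constructibility.

\begin{lemma}\label{terms}
\begin{enumerate}
\item Let $\beta<\kappa$ and $S\in L_\beta$, and let $\psi$ be an $\in$-formula with
parameters in $L_\beta$. The assertion $L_\beta[y]\models\psi(y)$ about a set
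$y\subseteq S$ is equivalent, in all outer models, to a Boolean combination of the
statements $e\in y$. This combination is obtained from $\beta,S,\psi$ by an
absolute recursion.
\item Suppose, in an outer model, that $A\subseteq L_\kappa$, that $\kappa$ is regular
in $L[A]$, and that $x\in L[A]$ is a subset of some $S\in L_\kappa$. Then there
is a family $\langle B_e:e\in S\rangle\in L_\kappa$ of Boolean combinations of
statements $c\in A$ such that $x=\{e:B_e\text{ is true}\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), use the ramified language for $L_\beta[y]$ and replace the quantifiers by
disjunctions and conjunctions over its names. In (ii), condensation gives
$x\in L_\beta[A\cap L_\delta]$ for some $\delta<\beta<\kappa$. Then $x$ is definable
in such a model from its position in the canonical well-ordering, and (i) applies.
\end{proof}

\begin{definition}
Let $p$ be a bounded condition and $B$ an event. We write $p\lf B$ if there are a
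successor cardinal $\lambda$ such that $B$ is below $\lambda$, and a condition
$q\subseteq p$ in $\PP_\lambda$ which forces in $\PP_\lambda$ that the generic
function satisfies $B$.
\end{definition}

Any partition of the indices into two sets splits $\PP_\lambda$ into a product.
Thus whether $q$ forces $B$ in $\PP_\lambda$ depends only on the factor given by the
indices occurring in $q$ or $B$. It follows that this is a local relation of
$q,B,\lambda$. Hence $\lf$ is $\Sigma_2$ over $L_\kappa$. It is invariant under
permutations of the indices.

\section{Labels}\label{lab}

Call a limit cardinal $\eta$ \emph{correct} if $L_\eta$ is a $\Sigma_{n-2}$-elementary
substructure of $L_\kappa$ (a fully elementary one if $n=\omega$). If $t$ is a term
with domain $[\omega,\omega_1)$, then by unfolding the definition of decoding we
express the statement $t[R]^*(\mu)=e$ by an event, written $t^*(\mu)=e$.

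\begin{lemma}\label{labels}
There is a function $\ell$ with values in $\{0,1\}$, defined on some points of the
form $\langle i,\mu\rangle$, where $\mu>i$ is a successor cardinal, and on at most
one point of each level, such that:
\begin{enumerate}
\item if $n<\omega$ then $\ell$ is $\Delta_{n-1}$ over $L_\kappa$, without parameters;
\item $\ell\cap L_\eta\in L_\eta$ for unboundedly many correct $\eta$;
\item if $p$ is a bounded condition agreeing with $\ell$, and $t$ is a term with
domain $[\omega,\omega_1)$ in which the index $i$ does not occur, then there are
a bounded condition $q\supseteq p$ agreeing with $\ell$ and a point
$\langle i,\mu\rangle\in\dom\ell$ such that $q\lf t^*(\mu)=1-\ell(i,\mu)$.
\end{enumerate}
\end{lemma}

\begin{proof}
List in the order $<_L$ all triples $\langle i,p,t\rangle$ where $p$ is a bounded
condition and $i,t$ are as in (iii). At step $\gamma<\kappa$ we treat the $\gamma$th
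triple. Let $\ell_\gamma$ be the part of $\ell$ defined earlier. It is a bounded
condition, since its points are not singular and lie on no ladder. Let
$\eta_\gamma$ be the least correct cardinal such that $L_{\eta_\gamma}$ contains the
triple and the record of all earlier steps. Put $\mu=\eta_\gamma^+$.

If $p$ does not agree with $\ell_\gamma$, let $\ell(i,\mu)=0$. Otherwise take the
least successor cardinal $\lambda>\mu$ such that both events $t^*(\mu)=e$ are below
$\lambda$. Take the $<_L$-least $q\supseteq p\cup\ell_\gamma$ in $\PP_\lambda$ which
forces one of them and satisfies $\langle i,\mu\rangle\notin\dom q$. There is such a
$q$, because these events can be decided without extending the part with index $i$.
If $q$ forces $t^*(\mu)=e$, let $\ell(i,\mu)=1-e$.

All points labelled later lie above the levels used by $q$. So $q$ agrees with
$\ell$, which proves (iii). The cardinals $\eta_\gamma$ witness (ii). Finally,
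correctness is a $\Pi_{n-2}$ property, and the other clauses of the recursion are
local. As $n-1\ge2$, this proves (i).
\end{proof}

\section{The forcing}

Fix $\ell$ as in Lemma~\ref{labels}. Let $E$ be the club of all limit cardinals $\eta$
such that $\langle L_\eta;\in,\ell\cap L_\eta\rangle\prec\langle L_\kappa;\in,\ell\rangle$.
For $\eta\in E$, let $\eta'$ be the next element of $E$. Say that $\eta\in E$ is a
\emph{gap} of a condition $p$ if $\dom p$ has no point with level in
$[\eta,\eta')$.

\begin{definition}
$\PP$ is the set of all conditions which agree with $\ell$ and whose gaps include a
club subset of $\kappa$.
\end{definition}

Members of $\PP$ which agree are compatible, and every constructible partition of
the indices into two sets splits $\PP$ into a product. The union $R$ of a
$\PP$-generic filter over $L$ is an assignment extending $\ell$, and the filter is
$\{p\in\PP:p\subseteq R\}$. We call such an $R$ a \emph{generic assignment}. It gives
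sets $X_i=\{\xi:R(i,\xi)=1\}$ and surjections $g_{i\theta}:\omega\to\theta$, where
$g_{i\theta}(k)=R(i,\theta,k)$.

The gaps are there to secure the next lemma.

\begin{lemma}\label{meet}
Let $D$ be a set of bounded conditions, definable with parameters over
$\langle L_\kappa;\in,\ell\rangle$. Suppose that every bounded condition agreeing with
$\ell$ has an extension in $D$ agreeing with $\ell$. Then every generic assignment
extends a member of $D$.
\end{lemma}

\begin{proof}
Let $p\in\PP$. Choose a gap $\eta$ of $p$ such that $L_\eta$ contains the parameters,
the slots of $p$, and each point of $\dom p$ of level $<\eta$. Then $p_0=p\cap L_\eta$
is a condition. Indeed, (C3) holds on the level $\eta$ because $p$ has no ones on
this level. Since $p_0\in L_{\eta'}$, it has an extension $q\in D\cap L_{\eta'}$ which
agrees with $\ell$. As $\eta$ is a gap, $q$ agrees with $p$, and $p\cup q\in\PP$.
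\end{proof}

\begin{lemma}\label{self}
If $R$ is generic then $X_i=(X_i\cap\omega_1)^*$ for all $i<\kappa$.
\end{lemma}

\begin{proof}
Let $p\in\PP$, and let $w=\langle i,\xi\rangle\in\dom p$ with $\xi\ge\omega_1$. The
extensions of $p$ used below affect boundedly many levels and no labelled
points, so we have only to check (C1)--(C3).

If $p(w)=0$ then the ones of $p$ are bounded in $b_w$, by (C1) or (C3). We can extend
$p$ by zeros to the whole of $b_w$, and this forces that $X_i\cap b_\xi$ is bounded.
If $p(w)=1$ and $w$ is singular, then $X_i\cap b_\xi$ is unbounded by (C3).

Suppose that $p(w)=1$ and $w$ has level $\mu^+$. The ladders in (C2) are different from
$b_w$, so $|b_w\cap\dom p|\le\mu$. It is enough to show that any sufficiently high
point $v\in b_w\setminus\dom p$ can be given the value $1$. This is clear if $v$ is
not singular. Let $\mu$ be a limit cardinal. For $\lambda\in c_\mu$, at most $\lambda$
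points of $\dom p$ lie in $\{i\}\times J_\lambda^{\cf\mu}$, by (C2). Hence, by
Lemma~\ref{ad}(ii), a tail of $b_v$ is disjoint from $\dom p$ if $v$ is high enough.
Give the value $1$ to $v$ and to the points of this tail. By Lemma~\ref{ad}(i), (C3)
is preserved at all other singular points.
\end{proof}

\section{Distributivity}

For a successor cardinal $\lambda$, let $\UU^\lambda$ be the set of all $p\in\PP$ whose
domain consists of points of level $\ge\lambda$.

\begin{theorem}\label{dist}
Any $\lambda$ open dense subsets of $\UU^\lambda$ have dense intersection.
\end{theorem}

\begin{proof}
Let $D_\alpha$, $\alpha<\lambda$, be these sets, and let $p_0\in\UU^\lambda$. Put
$\Theta=\kappa^{++}$. Let $x\in L_\Theta$ be a tuple consisting of $\kappa$, $\lambda$,
$p_0$, $\ell$, $E$, the system of ladders and the sequence of the sets $D_\alpha$. Let
$\beta_\alpha$, $\alpha\le\lambda$, be the first $\lambda+1$ ordinals $\beta$ such that
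$x\in L_\beta\prec L_\Theta$. For $\mu\ge\lambda$, let $M_\alpha(\mu)$ be the Skolem hull of
\[
\mu\cup\{x\}\cup\{\beta_\gamma:\gamma<\alpha\}
\]
in $L_\Theta$, or equivalently in $L_{\beta_\alpha}$. The sets
\[
C_\alpha=\{\eta\in E:\eta>\lambda\text{ and }M_\alpha(\eta)\cap\kappa=\eta\}
\]
form a decreasing sequence of clubs.

We define an increasing sequence of conditions $p_\alpha\in\UU^\lambda$,
$\alpha\le\lambda$, taking unions at limit steps. The construction up to $p_\alpha$ will
be definable in $L_\Theta$ from $x$ and $\beta_\alpha$. So $p_\alpha\in M_{\alpha+1}(\lambda)$.
This hull then contains a club of gaps of $p_\alpha$, and therefore every
$\eta\in C_{\alpha+1}$ is a gap of $p_\alpha$.

Given $p_\alpha$, call a cardinal $\mu\ge\lambda$ \emph{$\alpha$-active} if it lies in no
interval $[\eta,\eta')$ with $\eta\in C_{\alpha+1}$. For every $\alpha$-active $\mu$, add
to $p_\alpha$ a zero at each unlabelled point of level $\mu$ in
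$M_{\alpha+1}(\mu)\setminus\dom p_\alpha$. The result is in $\UU^\lambda$. Let
$p_{\alpha+1}$ be its $<_L$-least extension in $D_\alpha$.

It remains to show that $p_\alpha\in\UU^\lambda$ for limit $\alpha\le\lambda$. This
function agrees with $\ell$, satisfies (C1) and (C2), and all elements of $C_\alpha$ are its
gaps. To check (C3), let $w=\langle i,\xi\rangle$ be a singular point of level
$\rho>\lambda$, and assume that the ones of $p_\alpha$ are unbounded in $b_w$. We must
prove that $p_\alpha(w)=1$. Note that if $\mu\ge\lambda$ is a successor cardinal, then
$\mu\in M_{\gamma+1}(\mu)$, and so (C1) implies:
\begin{equation}\label{ones}
\text{all ones of $p_\gamma$ of level $\mu$ belong to $M_{\gamma+1}(\mu)$.}
\end{equation}

\emph{Case 1: $\xi\notin M_\alpha(\rho)$.}
Let $j:M_\alpha(\rho)\to L_{\bar\beta}$ be the transitive collapse. It is the identity on
$\rho$. We claim that $\bar\beta<\nu(\xi)$. Otherwise $L_{\bar\beta}$ contains $c_\rho$
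and a map of $\rho$ onto $\xi$. The first fact implies $j^{-1}(\rho)=\rho$. The second then
implies $j^{-1}(\xi)=\xi$, contrary to the case assumption.

The ordinals $j(\beta_\gamma)$, $\gamma<\alpha$, are cofinal in $\bar\beta$. By
elementarity, they are exactly the ordinals $\beta<\bar\beta$ with
$j(x)\in L_\beta\prec L_{\bar\beta}$. For $\lambda\le\mu<\rho$, the $j$-image of
$M_\alpha(\mu)$ is the Skolem hull in $L_{\bar\beta}$ of $\mu$, $j(x)$ and these ordinals.
Hence the function
\[
\chi(\mu)=\sup(M_\alpha(\mu)\cap\mu^+)\qquad(\mu\in c_\rho\setminus\lambda)
\]
is computed from $L_{\bar\beta}$, $j(x)$ and $c_\rho$, and belongs to $L_{\nu(\xi)}$. Thus
$f_\xi$ eventually dominates $\chi$. By \eqref{ones}, the ones of $p_\alpha$ are then bounded
in $b_w$. So this case cannot occur.

\emph{Case 2: $\xi\in M_\alpha(\rho)$.}
There are $\gamma<\alpha$ and $\mu_0\in[\lambda,\rho)$ with $\xi\in M_\gamma(\mu_0)$.
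Increasing $\gamma$, we may assume that $p_\gamma$ has a one in $b_w$ of some level
$\mu_1>\mu_0$. By \eqref{ones}, $i\in M_{\gamma+1}(\mu_1)$.

Let $\mu\in c_\rho$, $\mu\ge\mu_1$. Then $\langle i,f_\xi(\mu)\rangle\in M_{\gamma+1}(\mu)$.
Also $\mu$ is $\gamma$-active. To see this, let $\eta\in C_{\gamma+1}$. If $\eta\ge\mu_0$,
then $\xi\in M_{\gamma+1}(\eta)\cap\kappa=\eta$, so $\mu<\eta$. If $\eta<\mu_0$, then
$\eta'\le\mu_1\le\mu$, because $\eta$ is a gap of $p_\gamma$.

Thus $\dom p_{\gamma+1}$ includes a tail of $b_w$. So the ones of $p_{\gamma+1}$ are already
unbounded in $b_w$, and $p_{\gamma+1}(w)=1$ by (C3).
\end{proof}

\section{Key forcing properties}\label{key}

Let $R$ be a generic assignment, and let $\lambda=\mu^+$. Write $U$ for the restriction of
$R$ to the points of level $\ge\lambda$, and $W$ for its restriction to the points and
slots of level $<\lambda$. In $L[U]$ define the following poset $\WW$, ordered by
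extension. It consists of all functions $l\in L$, defined on some points and slots of
level $<\lambda$, such that $l\cup(Z\times\{0\})$ is a condition for some set $Z\in L$
of at most $\mu$ zeros of $U$ of level $\lambda$. Two members of $\WW$ are compatible
if and only if they agree.

If $p\in\PP$, and $u\in\UU^\lambda$ extends the restriction of $p$ to the points of level
$\ge\lambda$, then $p\cup u\in\PP$. This gives the usual \emph{factorization at $\lambda$}:
the function $U$ is $\UU^\lambda$-generic over $L$, the function $W$ is $\WW$-generic over
$L[U]$ below the condition $\ell\cap L_\lambda$, and the slots of level $\ge\lambda$ form an
independent factor. Conversely, any three such generic objects make up a generic
assignment. The same applies to $R\res b$ for any set $b\in L$ of indices.

We also use a standard consequence of the product theorem:
\begin{enumerate}
\item[$(\dagger)$] if $a\in L$ and $y\in L[R\res a]$ is a set of ordinals, then every set of
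ordinals in $L[R\res a]\cap L[y,R\res(\kappa\setminus a)]$ belongs to $L[y]$.
\end{enumerate}

\begin{lemma}\label{pres}
\begin{enumerate}
\item $\WW$ has the $\lambda^+$-chain condition in $L[U]$. Hence $\lambda^+$ is a cardinal in
$L[U,W]$.
\item $\kappa$ is regular in $L[R]$.
\item Let $a,b\in L$ be disjoint sets of indices, and let $y\in L[W\res a]$ be a set of
ordinals. Then every subset of $\lambda$ in $L[y,U\res b]$ belongs to $L[y]$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By Theorem~\ref{dist}, $\lambda^+$ is preserved in $L[U]$, and $\lambda^\mu=\lambda$ holds
there. A member of $\WW$ involves at most $\mu$ indices. By the $\Delta$-system lemma, among
$\lambda^+$ members of $\WW$ there are two which have the same ones, and the same part on
slots, at all their common indices. These two agree.

(ii) For each $\lambda$, the cofinality of $\kappa$ in $L[U,W]$ exceeds $\lambda$, by
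Theorem~\ref{dist} and (i). So $\kappa$ is regular in the model generated by the values of all
points. The forcing for the slots has finite conditions, and has the $\kappa$-chain condition
over that model by the $\Delta$-system lemma.

(iii) Such a subset belongs to $L[U][W\res a]$. By (i) it has a nice name of cardinality at most
$\lambda$ in $L[U]$, and this name is in $L$ by Theorem~\ref{dist}. So the subset belongs to
$L[W\res a]$. Now apply $(\dagger)$.
\end{proof}

The restriction of $R$ is not $\PP_\lambda$-generic. Nevertheless local forcing describes $R$
correctly. It is this fact that gives us the exact projective level.

\begin{lemma}\label{local}
An event $B$ holds under a generic assignment $R$ if and only if $p\lf B$ for some bounded
condition $p\subseteq R$.
\end{lemma}

\begin{proof}
Let $\lambda$ be any successor cardinal such that $B$ is below $\lambda$. Members of $\PP_\lambda$
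included in $R$ are compatible. So it suffices to find one such member $q$ which forces in
$\PP_\lambda$ that $B$ has the truth value it has under $R$.

Factor $R$ at $\lambda$. In $L[U]$ choose, for every subevent $C$ of $B$, a maximal antichain
$A_C\subseteq\WW$ of conditions deciding $C$. We require that if $C$ is an atom, then each
$l\in A_C$ is defined at the point or slot in question, and that if $l\in A_C$ forces a
disjunction $C$, then $l$ forces one of its disjuncts. For each $l\in A_C$ record the decision,
and a set $Z_l$ witnessing $l\in\WW$. The whole record has cardinality at most $\lambda$, so it
belongs to $L$ by Theorem~\ref{dist}. Conditions which agree cannot make contradictory decisions.
Therefore induction on subevents shows:
\begin{enumerate}
\item[$(\ddagger)$] if a function, in any outer model, extends a member $l_C$ of each $A_C$, then
it gives each $C$ the truth value recorded for $l_C$.
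\end{enumerate}

Take $u\subseteq U$ in $\UU^\lambda$ which forces all $A_C$ to be maximal antichains, and whose
domain contains the labelled point of level $\lambda$ if there is one. Let $q$ consist of the ones of
$u$ of level $\lambda$, of zeros on all the sets $Z_l$, and of that member of $A_B$ which is included
in $R$. Then $q\in\PP_\lambda$ and $q\subseteq R$.

Let $q'\supseteq q$ be in $\PP_\lambda$, and let $l'$ be its part below the level $\lambda$. The zeros
of $q'$ of level $\lambda$ can be added to $u$, and the resulting condition forces $l'\in\WW$. Hence,
for each $C$, the function $l'$ agrees with some $l\in A_C$, and then $q'\cup l\in\PP_\lambda$. So $q$
forces in $\PP_\lambda$ that the generic function extends a member of each $A_C$. By $(\ddagger)$, $q$ is
as required.
\end{proof}

\section{The model}\label{mod}

An \emph{input} is a formal statement $\gamma\in Y$, where $\gamma<\kappa$. An \emph{operation} of length
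$\varepsilon$, where $0<\varepsilon<\kappa$, is a sequence $\langle B_\xi:\xi<\varepsilon\rangle\in L_\kappa$
of Boolean combinations of inputs and of atoms with indices below $\varepsilon$.

By routine bookkeeping, fix a sequence $\langle\delta_\alpha,F_\alpha:\alpha<\kappa\rangle$, which is
$\Delta_2$ over $L_\kappa$ without parameters, with the following properties. The ordinals
$\delta_\alpha<\kappa$ form a continuous sequence starting with $\delta_0=2$. Each $F_\alpha$ is an operation
whose inputs concern only ordinals below $\delta_\alpha$, and $\delta_{\alpha+1}=\delta_\alpha+\varepsilon$,
where $\varepsilon$ is the length of $F_\alpha$. Every operation occurs unboundedly often.

\begin{definition}
\textbf{Fix a generic assignment $R$.} Define $Y\subseteq[2,\kappa)$ by recursion. If
$F_\alpha=\langle B_\xi:\xi<\varepsilon\rangle$, then let $\delta_\alpha+\xi\in Y$ if and only if $B_\xi$ is true.
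Here the inputs refer to $Y\cap\delta_\alpha$, and the atoms are evaluated by $R$ after each index $i$ is
replaced by $\delta_\alpha+i$. Put $Y_\alpha=Y\cap\delta_\alpha$ and $N=L[Y]$.
\end{definition}

The indices $0$ and $1$ are not used here. They are reserved for Section~\ref{sma}. For $\alpha\le\beta$,
successive substitution describes $Y_\beta$ by Boolean combinations of inputs below $\delta_\alpha$ and of atoms with
indices in $[\delta_\alpha,\delta_\beta)$. In particular,
\begin{equation}\label{steps}
Y_\beta\in L[Y_\alpha,R\res[\delta_\alpha,\delta_\beta)]
\qquad\text{and}\qquad
N\subseteq L[Y_\alpha,R\res[\delta_\alpha,\kappa)].
\end{equation}

The model $N$ satisfies $\ZFC$ and lies between $L$ and $L[R]$, so it is a set-generic extension of $L$. For
each $\theta$, some operation copies a function $g_{i\theta}$ into $Y$. By Lemma~\ref{pres}(ii) and condensation,
\[
\omega_1^N=\kappa,\qquad \HC^N=L_\kappa[Y].
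\]
So every real of $N$ belongs to some $L[Y_\alpha]$. By Lemma~\ref{pres}(i), unboundedly many cardinals below
$\kappa$ are preserved in $L[Y_\alpha]$. Hence $\kappa$ is inaccessible in $L[Y_\alpha]$.

\section{The well-ordering}\label{wo}

Say that an index $i$ is \emph{present} if $N$ contains a set $x\subseteq[\omega,\omega_1^L)$ such that
$x^*(\mu)=\ell(i,\mu)$ for all $\langle i,\mu\rangle\in\dom\ell$.

For $\gamma<\kappa$, consider the operation of length $\omega_1^L$ whose $\xi$th entry is false for finite $\xi$, and for
infinite $\xi$ is
\[
(\gamma\notin Y\ \wedge\ \xi\in X_0)\ \vee\ (\gamma\in Y\ \wedge\ \xi\in X_1).
\]
Let $d(\gamma)=\delta_\alpha$, where $\alpha$ is the first step at which this operation occurs.

\begin{lemma}\label{present}
For $e\in\{0,1\}$, the index $d(\gamma)+e$ is present if and only if $Y(\gamma)=e$.
\end{lemma}

\begin{proof}
Let $i=d(\gamma)+e$. If $Y(\gamma)=e$, then the operation puts $x=X_i\cap\omega_1^L$ into $N$. By
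Lemma~\ref{self}, $x^*=X_i$. Since $R$ extends $\ell$, the index $i$ is present.

If $Y(\gamma)\ne e$, then $R\res\{i\}$ has no influence on $Y$. So $N\subseteq L[R\res(\kappa\setminus\{i\})]$.
By Lemma~\ref{terms}, every $x\subseteq[\omega,\omega_1^L)$ in $N$ is the value $t[R]$ of a term in which $i$ does not
occur. Lemmas~\ref{labels}(iii), \ref{meet} and~\ref{local} give a point $\langle i,\mu\rangle\in\dom\ell$ with
$x^*(\mu)\ne\ell(i,\mu)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}\,\textup{(ii)}]
Let $n<\omega$, and argue in $N$. The set $L_\kappa$ is $\Sigma_1$ over $\HC$, so $\ell$ is $\Delta_{n-1}$ and $d$ is
$\Delta_2$ over $\HC$. The relation $x^*(\mu)=e$ is also $\Delta_2$, as it is computed from $x$ and any $L_\eta$, where
$\eta>\mu$ is a limit cardinal of $L$. Thus presence is a $\Sigma_n$ property. By Lemma~\ref{present}, $Y$ is
$\Delta_n$ over $\HC$, without parameters.

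The class of $\Delta_n$ relations over $\HC$ is closed under bounded quantifiers, so the function
$\beta\mapsto L_\beta[Y]$ is $\Delta_n$ as well. Therefore the canonical well-ordering of the reals of $L_\kappa[Y]$,
and the relation ``$u$ enumerates the predecessors of $x$'', are $\Delta_n$ over $\HC$. By the usual translation they
are $\Delta^1_{n+1}$. Uniformization of $\Sigma^1_m$ sets for $m>n$ follows by Addison's argument \cite{Ad}: in each
cross-section, take the least pair consisting of an element and a witness of its membership.
\end{proof}

If $n=\omega$, then Lemma~\ref{present} still shows that $Y\in L(\mathbb R)^N$. Hence $N=L(\mathbb R)^N$, and this model
satisfies the axiom of choice.

\section{Auxiliary forcing relation}\label{aux}

\textbf{The definitions of this section are made in $L$.} They involve neither the labels nor the order in which the
operations are performed.

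A \emph{stage} is a pair $\sigma=\langle a,T\rangle\in L_\kappa$, where $a$ is a set of indices and $T$ is a set of events
with indices in $a$. One should think of $a$ as the indices already used, and of $T$ as the information kept from
them. A stage $\langle a',T'\rangle$ \emph{extends} $\sigma$ if $a\subseteq a'$, $T\subseteq T'$, and each member of $T'$
is a Boolean combination of members of $T$ and of atoms with indices in $a'\setminus a$. Thus an extension has no access
to discarded information.

A \emph{formula over $\sigma$} is a closed prenex formula of second-order arithmetic whose parameters are real terms with
entries in $T$. If $\varphi$ is such a formula, then $\varphi^-$ is the prenex form of its negation. For an assignment
$R'$, the formula $\varphi[R']$ is obtained by replacing each parameter $t$ by $t[R']$.

\begin{definition}
Let $p$ be a bounded condition, $\sigma$ a stage, and $\varphi$ a formula over $\sigma$. We define $p\fo\sigma\varphi$ by
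induction.
\begin{enumerate}
\item[(I)] Let $\varphi$ be $\Pi^1_2$, with parameters $\vec t$. Then $p\fo\sigma\varphi$ if, for some successor cardinal
$\lambda$ such that the terms $\vec t$ are below $\lambda$, we have $p\lf B$, where $B$ is the event expressing
$L_{\lambda^+}[\vec t\,]\models\varphi$ by Lemma~\ref{terms}(i).
\item[(II)] Let $\varphi$ be $\exists v\,\psi(v)$, where $\psi$ is $\Pi^1_m$ and $m\ge2$. Then $p\fo\sigma\varphi$ if there are
an extension $\sigma'=\langle a',T'\rangle$ of $\sigma$ and a real term $s$ with entries in $T'$ such that
$p\fo{\sigma'}\psi(s)$.
\item[(III)] Let $\varphi$ be $\Pi^1_m$, $m\ge3$. Then $p\fo\sigma\varphi$ if there is no bounded condition $q\supseteq p$ with
$q\fo\sigma\varphi^-$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{forc}
The relation $p\fo\sigma\varphi$ is preserved when $p$ is extended. It is also preserved when a permutation of the indices is applied
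to $p$, $\sigma$ and $\varphi$ simultaneously. For $m\ge3$, its restriction to $\Sigma^1_m$ formulas is $\Sigma_{m-1}$ over
$L_\kappa$.
\end{lemma}

\begin{proof}
All claims follow by induction. For the last one, clause (I) is $\Sigma_2$, as $\lf$ is. So the relation is $\Sigma_2$ for
$\Sigma^1_3$ formulas. Each further use of (III) and then (II) adds one alternation.
\end{proof}

\begin{lemma}\label{decide}
Let $\varphi$ be a $\Sigma^1_m$ formula over $\sigma$, where $3\le m<n$. Then every generic assignment includes a bounded
condition $p$ such that $p\fo\sigma\varphi$ or $p\fo\sigma\varphi^-$.
\end{lemma}

\begin{proof}
We verify the hypothesis of Lemma~\ref{meet}. Let $p_0$ be a bounded condition agreeing with $\ell$. By
Lemma~\ref{labels}(ii), there is a correct $\eta$ such that $L_\eta$ contains $\sigma$, $\varphi$ and the condition
$p_1=p_0\cup(\ell\cap L_\eta)$. If $p_1\fo\sigma\varphi^-$, we are done. Otherwise some $q\supseteq p_1$ satisfies
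$q\fo\sigma\varphi$. This is a $\Sigma_{m-1}$ statement, so by correctness there is such a $q$ in $L_\eta$. It agrees with
$\ell$, because it includes $\ell\cap L_\eta$.
\end{proof}

\section{Auxiliary forcing relation: the truth lemma}\label{tru}

We shall describe the fixed model $N$ by means of several different assignments. A \emph{variant} of $R$ is a generic
assignment $R'\in L[R]$ which coincides with $R$ outside a bounded set of indices.

\begin{definition}
A stage $\sigma=\langle a,T\rangle$ is a \emph{base} for a variant $R'$ if $T[R']\in N$ and there is $\alpha<\kappa$ such that
$a\subseteq\delta_\alpha$, the assignments $R'$ and $R$ coincide at all indices $\ge\delta_\alpha$, and
\begin{equation}\label{base}
Y_\alpha\in L\bigl[\,T[R'],\ R'\res(\delta_\alpha\setminus a)\,\bigr].
\end{equation}
\end{definition}

By \eqref{steps}, all larger $\alpha$ then have the same properties, and
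\begin{equation}\label{over}
N\subseteq L\bigl[\,T[R'],\ R'\res(\kappa\setminus a)\,\bigr].
\end{equation}

\begin{lemma}\label{truth}
Let $\sigma=\langle a,T\rangle$ be a base for a variant $R'$, let $\varphi$ be a formula over $\sigma$, and let $2\le m<n$.
If $\varphi$ is $\Pi^1_m$, then \textup{(a)} and \textup{(b)} below are equivalent. If $\varphi$ is $\Sigma^1_{m+1}$, then all
three statements are equivalent.
\begin{enumerate}
\item[\textup{(a)}] $N\models\varphi[R']$.
\item[\textup{(b)}] $p\fo\sigma\varphi$ for some $p\subseteq R'$.
\item[\textup{(c)}] $p\fo\sigma\varphi$ for some $p$ with $p\res a\subseteq R'$.
\end{enumerate}
\end{lemma}

\begin{proof}
We argue by induction on the formula, for all bases at once.

\textbf{$\Pi^1_2$ formulas.} Let the parameters of $\varphi$ be below a successor cardinal $\lambda$, and let $z\in N$ be the tuple of their
values. By Lemma~\ref{pres}(i), $\lambda^+$ is a cardinal in $L[z]$. So $L_{\lambda^+}[z]$ contains all reals of $L[z]$. By
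Shoenfield's theorem, $\varphi[R']$ holds in $N$ if and only if it holds in $L_{\lambda^+}[z]$. Now use Lemma~\ref{local}.

\textbf{From $\Sigma^1_m$ to $\Pi^1_m$, for $3\le m<n$.} By Lemma~\ref{decide}, some $p\subseteq R'$ satisfies $p\fo\sigma\varphi$ or
$p\fo\sigma\varphi^-$. Conditions included in $R'$ are compatible, so by (III) the two alternatives cannot both occur, even for
different $p$. By the inductive hypothesis, the second occurs exactly when $\varphi[R']$ is false in $N$.

\textbf{From $\Pi^1_m$ to $\Sigma^1_{m+1}$.} Let $\varphi$ be $\exists v\,\psi(v)$. Clearly (b) implies (c).

\emph{(a) implies (b).} Let $v\in N$ be a witness. Take $\alpha$ as in the definition of a base, and so large that
$v\in L[Y_\alpha]$. By \eqref{base} and Lemma~\ref{terms}, there are terms $t$ and $s$ with $t[R']=Y_\alpha$ and $s[R']=v$, whose
entries are Boolean combinations of members of $T$ and of atoms with indices in $\delta_\alpha\setminus a$. Let $T'$ consist of $T$ and
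these entries. Then $\sigma'=\langle\delta_\alpha,T'\rangle$ extends $\sigma$. It is a base for $R'$, since
$L[T'[R']]=L[T[R'],Y_\alpha]$. By the inductive hypothesis, $p\fo{\sigma'}\psi(s)$ for some $p\subseteq R'$.

\emph{(c) implies (a).} Let $p\fo{\sigma'}\psi(s)$, where $\sigma'=\langle a',T'\rangle$ extends $\sigma$ and $p\res a\subseteq R'$. We look
for a copy of $\sigma'$ among the later steps of the construction of $Y$.

Take $\alpha$ as in the definition of a base, and so large that $T[R']\in L[Y_\alpha]$ and $\delta_\alpha$ exceeds all indices occurring in
$a'$ or $p$. By Lemma~\ref{terms}, there is a constructible family of Boolean combinations $\widehat B$ of inputs below $\delta_\alpha$, one for each
$B\in T$, such that $\widehat B$ is true of $Y$ if and only if $R'\models B$. Express the members of $T'$ through members of $T$ and atoms with indices in
$a'\setminus a$, and in these expressions replace each $B\in T$ by $\widehat B$. List the results, with repetitions if needed, in a constructible
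sequence $F$ of some length $\varepsilon\ge\delta_\alpha$. Then $F$ is an operation.

For $\beta\ge\alpha$ with $F_\beta=F$, let $\pi_\beta$ be the permutation which exchanges $i$ with $\delta_\beta+i$ for each
$i\in\delta_\alpha\setminus a$, and fixes all other indices. Put $p'=p\res(\kappa\setminus a)$. Given a bounded condition $q$, the condition
$\pi_\beta p'$ has no index in common with $q$ if $\beta$ is large. For large $\beta$ it also contains no labelled point, since a labelled point
$\langle i,\mu\rangle$ has $\mu>i$. So Lemma~\ref{meet} gives such a $\beta$ with $\pi_\beta p'\subseteq R$. Write $\pi=\pi_\beta$. Then
$\pi p\subseteq R'$.

We claim that $\pi\sigma'$ is a base for $R'$. By the choice of $F$, the part of $Y$ defined at step $\beta$ lists the truth values under $R'$ of the
members of $\pi T'$. Hence $(\pi T')[R']\in N$, and $Y\cap[\delta_\beta,\delta_{\beta+1})$ belongs to $L[(\pi T')[R']]$. Further,
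$Y_\beta\in L[T[R'],R'\res(\delta_\beta\setminus a)]$ by \eqref{base}. Here $T\subseteq\pi T'$, and $\delta_\beta\setminus a$ is disjoint from
$\pi a'$. Therefore $\beta+1$ witnesses that $\pi\sigma'$ is a base.

The permutation $\pi$ fixes $a$ pointwise, and so fixes the parameters of $\varphi$. By Lemma~\ref{forc}, $\pi p\fo{\pi\sigma'}\psi(\pi s)$. By the
inductive hypothesis, the real $(\pi s)[R']\in N$ witnesses $\varphi[R']$ in $N$.
\end{proof}

\section{Small generic sets in the model}\label{sma}

Recall the absorption property of the collapse: if a poset $Q$ has cardinality at most $|\theta|$, then $Q\times\Col(\omega,\theta)$ and
$\Col(\omega,\theta)$ have isomorphic Boolean completions \cite[Lemma 26.7]{Je}. If such an isomorphism is chosen in a model $M$, then it also matches
the generic objects for the two posets over every larger model.

\textbf{In this section we fix} $\alpha<\kappa$, and put $y=Y_\alpha$ and $a=[2,\delta_\alpha)$. We also fix, in $L[y]$, a real $z$, a poset $\bA$ whose
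underlying set is a subset of some $\theta<\kappa$, and an $\bA$-name $\dot r$ of a real. Let $\mathcal H$ be the set of all filters $h\in N$ which are
$\bA$-generic over $L[y]$. Choose in $L[y]$ an isomorphism as above for $Q=\bA$. Write $h*g$ for the generic function which corresponds to a generic pair
$\langle h,g\rangle$.

Let $t_y$ be a term with indices in $a$ such that $t_y[R]=y$. By Lemma~\ref{terms}, there is a term $t_z$ for $z$, built from the entries of $t_y$.
There are also terms $t_h$ and $t_r$, built from the entries of $t_y$ and from atoms concerning $g_{0\theta}$, with the following property. If an assignment
coincides with $R$ on $a$, and its function $g_{0\theta}$ is $h*g$ for a pair $\langle h,g\rangle$ generic over $L[y]$, then it gives $t_h$ and $t_r$ the values
$h$ and $\dot r[h]$. To obtain these terms, take nice $\Col(\omega,\theta)$-names for $h$ and $\dot r[h]$ in $L[y]$, and apply Lemma~\ref{terms} to the names.

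Let $T$ be the set of entries of these four terms, and let $\sigma=\langle a\cup\{0\},T\rangle$. This single stage serves for all $h\in\mathcal H$.

\begin{lemma}\label{absorb}
For each $h\in\mathcal H$ there is a variant $R^h$ of $R$ such that:
\begin{enumerate}
\item $R^h$ coincides with $R$ at the indices in $a\cup\{0\}$, except that $g_{0\theta}$ is replaced by $h*g_{0\theta}$;
\item $L[T[R^h]]=L[y,h]$, and $\sigma$ is a base for $R^h$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $\beta>\alpha$ with $h\in L[Y_\beta]$, and put $b=[\delta_\alpha,\delta_\beta)$. Factor $R$ at a successor cardinal $\lambda>\theta$ so large that
$y\in L[W\res a]$ and $Y_\beta\in L[y,W\res b]$. Put
\[
k=W\res b,\qquad M=L[y,U\res b].
\]
Let $Q\in M$ be the poset of all $l\in\WW$ with indices in $b$ which extend $(\ell\cap L_\lambda)\res b$. Take $\theta'<\kappa$ with
$Q\subseteq L_{\theta'}$, and put $g=g_{0\theta}$ and $g'=g_{1\theta'}$. Let $M'\supseteq M$ be the model generated over $L$ by the whole of $R$ except
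$k$, $g$ and $g'$. By the factorization, $\langle k,g,g'\rangle$ is generic over $M'$ for
\begin{equation}\label{prod}
Q\times\Col(\omega,\theta)\times\Col(\omega,\theta').
\end{equation}
Moreover, if we replace this triple by any other triple in $L[R]$ which is generic over $M'$ for \eqref{prod}, then we obtain a variant of $R$.

By Lemma~\ref{pres}(iii), $h$ is $\bA$-generic over $M$. Also $h\in M[k]$. So, in $M$, the restriction of $Q$ to some condition included in $k$ is
equivalent to a restriction of the completion of $\bA$, which adds $h$, followed by a quotient forcing. This equivalence persists in $M'$. Thus $h$ is
$\bA$-generic over $M'$, and $k$ is generic over $M'[h]$ for a poset $Q/h\subseteq Q$ which belongs to $M[h]$.

Use absorption in $M$ to split $g'$ into a pair $\langle\tilde k,g''\rangle$, generic for $Q\times\Col(\omega,\theta')$ over $M'[k,g]$. Then
$\langle h,g,\tilde k\rangle$ is generic over $M'$ for the product of the three posets concerned. Also $\langle k,g''\rangle$ is generic over
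$M'[h,g,\tilde k]$ for $(Q/h)\times\Col(\omega,\theta')$. Use absorption in $M[h]$ to merge $k$ and $g''$ into one generic function
$\tilde g:\omega\to\theta'$. Then $k\in M[h,\tilde g]$, and $\langle\tilde k,h*g,\tilde g\rangle$ is generic over $M'$ for \eqref{prod}.

Let $R^h$ be the variant given by this triple. It satisfies (i), so $L[T[R^h]]=L[y,h]\subseteq N$. Finally,
\[
Y_\beta\in L[y,k]\subseteq L[y,h,U\res b,\tilde g],
\]
and both $U\res b$ and $\tilde g$ are parts of $R^h\res(b\cup\{1\})$. As $b\cup\{1\}=\delta_\beta\setminus(a\cup\{0\})$, the ordinal $\beta$ witnesses that
$\sigma$ is a base for $R^h$.
\end{proof}

\begin{theorem}\label{open}
Let $\varphi(u,v)$ be a $\Sigma^1_m$ formula, where $m$ is finite and $3\le m\le n$. Then there is a set $D\subseteq\bA$ in $N$ such that, for all
$h\in\mathcal H$,
\[
N\models\varphi(z,\dot r[h])\iff h\cap D\ne\emptyset.
\]
\end{theorem}

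\begin{proof}
In $N$, let $D$ be the set of all $s\in\bA$ such that $\varphi(z,\dot r[h'])$ holds for every $h'\in\mathcal H$ containing $s$. We have to prove only the
implication from left to right.

Suppose that $N\models\varphi(z,\dot r[h])$. By Lemmas~\ref{absorb} and~\ref{truth}, some $p\subseteq R^h$ satisfies $p\fo\sigma\varphi(t_z,t_r)$. The
condition $p$ specifies finitely many values of $h*g_{0\theta}$. These values are forced over $L[y]$ by a pair consisting of some $s\in h$ and a finite part
of $g_{0\theta}$. If $h'\in\mathcal H$ contains $s$, then $h'*g_{0\theta}$ takes the same values. So $p\res(a\cup\{0\})\subseteq R^{h'}$, by
Lemma~\ref{absorb}(i). Now the implication from (c) to (a) in Lemma~\ref{truth} gives $N\models\varphi(z,\dot r[h'])$. Thus $s\in h\cap D$.
\end{proof}

\section{Regularity properties}\label{reg}

\begin{proof}[Proof of Theorem~\ref{main}\,\textup{(i)} and Theorem~\ref{limit}]
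We argue in $N$. Let $A=\{x:\varphi(z,x)\}$, where $\varphi$ is as in Theorem~\ref{open}. Choose $y=Y_\alpha$ with $z\in L[y]$. Recall that $\omega_1^N$ is
inaccessible in $L[y]$. We apply Theorem~\ref{open} to three posets of $L[y]$, in each case with the canonical name of the generic real. The set $D$ is
always countable.

For Cohen forcing, we see that $A$ coincides with an open set on the set of all Cohen reals over $L[y]$. The latter set is comeager, so $A$ has the
Baire property.

For the forcing with closed sets of positive measure, we see that $A$ coincides with an $F_\sigma$ set on the set of all random reals over $L[y]$. The latter set
has full measure, so $A$ is measurable.

For $A\subseteq[\omega]^\omega$, use Mathias forcing. Let $x$ be a Mathias real over $L[y]$. All infinite subsets of $x$ are Mathias reals over $L[y]$
\cite{Ma}. Hence $A\cap[x]^\omega$ is the trace on $[x]^\omega$ of a countable union of Ellentuck neighbourhoods, and so is Borel. By the Galvin--Prikry theorem
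\cite{GP}, there is an infinite $x'\subseteq x$ such that $[x']^\omega$ is included in $A$ or disjoint from $A$.

For finite $n$, this proves Theorem~\ref{main}(i). For $n=\omega$ it applies to all projective sets, and Theorem~\ref{limit} follows by the remark at the end of
Section~\ref{wo}.
\end{proof}

\section{A non-uniformizable set}\label{non}

\begin{proof}[Proof of Theorem~\ref{main}\,\textup{(iii)}]
All cross-sections of $\Lambda$ are non-empty in $N$. Suppose that in $N$ a function $f$ with $\Sigma^1_n(z)$ graph uniformizes $\Lambda$. We view reals as subsets
of $\omega$. Choose $y=Y_\alpha$ such that $z\in L[y]$ and $\delta_\alpha$ is infinite. Use the notation of Section~\ref{sma}, with $\bA$ a copy of
$\Col(\omega,\delta_\alpha)$, and with $\dot r$ a name such that $L[\dot r[h]]=L[y,h]$ for all generic $h$. Take any $h\in\mathcal H$, and let $x=\dot r[h]$.

The statement $j\in f(x)$ is $\Sigma^1_n$ in $z$ and $x$, uniformly in $j$. By the equivalence of (a) and (c) in Lemma~\ref{truth}, $f(x)$ belongs to
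$L[R^h\res(a\cup\{0\})]$. By \eqref{over} and Lemma~\ref{absorb}(ii), it also belongs to $L[x,R^h\res(\kappa\setminus(a\cup\{0\}))]$. So $f(x)\in L[x]$ by
$(\dagger)$. This contradicts $\langle x,f(x)\rangle\in\Lambda$, and completes the proof of Theorem~\ref{main}.
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{Ad} J.\,W.~Addison, Some consequences of the axiom of constructibility,
\emph{Fund. Math.} 46 (1959), 337--357.

\bibitem{BJW} A.~Beller, R.~Jensen and P.~Welch, \emph{Coding the Universe},
London Math. Soc. Lecture Note Ser. 47, Cambridge University Press, 1982.

\bibitem{Fr} S.\,D.~Friedman, \emph{Fine Structure and Class Forcing}, de Gruyter, Berlin, 2000.

\bibitem{FS} S.\,D.~Friedman and R.~Schindler, Universally Baire sets and definable well-orderings of the reals,
\emph{J. Symbolic Logic} 68 (2003), 1065--1081.

\bibitem{FSc} S.\,D.~Friedman and D.~Schrittesser, \emph{Projective Measure without Projective Baire},
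Mem. Amer. Math. Soc., no.~1298, 2020.

\bibitem{GP} F.~Galvin and K.~Prikry, Borel sets and Ramsey's theorem,
\emph{J. Symbolic Logic} 38 (1973), 193--198.

\bibitem{HM} S.~Hoffelner and S.~M\"uller, On a local variant of the 12th Delfino problem --- the $\Sigma$-side,
arXiv:2606.13199, 2026.

\bibitem{Je} T.~Jech, \emph{Set Theory}, third millennium edition, Springer, 2003.

\bibitem{JS} R.\,B.~Jensen and R.\,M.~Solovay, Some applications of almost disjoint sets, in
\emph{Mathematical Logic and Foundations of Set Theory}, North-Holland, 1970, 84--104.

\bibitem{KL19} V.~Kanovei and V.~Lyubetsky, Non-uniformizable sets with countable cross-sections on a given level of the
projective hierarchy, \emph{Fund. Math.} 245 (2019), 175--215.

\bibitem{KL24} V.~Kanovei and V.~Lyubetsky, A good lightface $\Delta^1_n$ well-ordering of the reals does not imply the
existence of boldface $\boldsymbol\Delta^1_{n-1}$ well-orderings, \emph{Ann. Pure Appl. Logic} 175 (2024), 103426.

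\bibitem{Le} A.~Levy, Definability in axiomatic set theory I, in \emph{Logic, Methodology and Philosophy of Science},
North-Holland, 1965, 127--151.

\bibitem{Lu} N.~Lusin, Sur le probl\`eme de M.\,J.~Hadamard d'uniformisation des ensembles,
\emph{C. R. Acad. Sci. Paris} 190 (1930), 349--351.

\bibitem{Ma} A.\,R.\,D.~Mathias, Happy families, \emph{Ann. Math. Logic} 12 (1977), 59--111.

\bibitem{Sh} S.~Shelah, Can you take Solovay's inaccessible away?, \emph{Israel J. Math.} 48 (1984), 1--47.

\bibitem{So} R.\,M.~Solovay, A model of set-theory in which every set of reals is Lebesgue measurable,
\emph{Ann. of Math.} 92 (1970), 1--56.

\bibitem{St} J.\,R.~Steel, Projectively well-ordered inner models, \emph{Ann. Pure Appl. Logic} 74 (1995), 77--104.

\end{thebibliography}

\end{document}
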